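# Exact counting in adversarial dynamic networks in $O(n^{7/4+\varepsilon})$ rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the dynamic network model of Kuhn, Lynch and Oshman, an adversary chooses a new connected graph in every round, and nodes broadcast $O(\log n)$-bit messages without knowing their neighbors. The best known algorithms for counting the nodes exactly take $O(n^2)$ rounds deterministically and $O(n^2/\log n)$ rounds with randomization. We give a deterministic, terminating algorithm that takes $O(n^{7/4+\varepsilon})$ rounds and needs no prior bound on $n$. The same bound holds for exact sums, averages and medians. The algorithm adapts the idea of Sahu, Jakovetić and Kar of running consensus on each coordinate of a high-dimensional vector only among the nodes interested in it.

## 1. Introduction

### Model

There are $n$ nodes with distinct positive integer identifiers of $O(\log n)$ bits. They start simultaneously, and each knows only its own identifier. In round $t$, each node chooses one message. An adversary, who sees all states and messages, then chooses a connected undirected graph $G_t$ on the nodes. Each node receives the messages of its neighbors in $G_t$.

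This is the 1-interval-connected model of [1]. Our messages always include the sender's identifier, so a node learns who its neighbors were after the round.

### Previous results

The best previous algorithms for exact counting with $O(\log n)$-bit messages deliver all identifiers to all nodes.

| Reference | Rounds | Guarantee |
|---|---|---|
| Kuhn, Lynch, Oshman [1] | $O(n^2)$ | deterministic |
| Haeupler, Karger [2] | $O(n^2/\log n)$ | randomized; the adversary does not see the current round's coins |
| **This paper** | $O(n^{7/4+\varepsilon})$ | deterministic |

All-to-all dissemination by token forwarding requires $\Omega(n^2/\log n)$ rounds [3, 4]. The connection between counting and dissemination goes back to [1]. To my knowledge, it has remained open whether exact counting is possible in $O(n^{2-\delta})$ rounds for any $\delta>0$, even with randomization. The November 2026 paper [5] still quotes the $O(n^2)$ bound.

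Faster algorithms are known for approximate counting [1], for larger messages [1, 2], and for more stable networks of small backbone diameter [6]. Without identifiers, but with a leader, $O(n^3)$ rounds suffice [7]. For averaging on time-varying graphs, the classical convergence bound is also quadratic in $n$ [8].

### New results

**Theorem 1.** For every fixed integer $J\ge1$ there is a deterministic algorithm with $O(\log n)$-bit messages and polynomial local computation in which all nodes output $n$ and halt simultaneously after
$$O\!\left(n^{\frac74+\frac1{16J+4}}\log n\right)$$
rounds, against every adversary.

**Corollary 2.** Suppose each node holds an integer of absolute value $n^{O(1)}$. For every $\varepsilon>0$, the exact sum, average and median can be computed deterministically in $O(n^{7/4+\varepsilon})$ rounds with $O(\log n)$-bit messages.

Exact aggregation is therefore polynomially easier than all-to-all dissemination by token forwarding. I do not claim that the exponent is optimal, and the constants are not optimized.

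### Approach and credits

Each node starts with the same load, and we move the total load into a publicly known account. A global announcement costs $\Theta(n)$ rounds. We therefore want each announcement to withdraw load from about $s\approx n^{1/4}$ nodes, in a total amount that the announcer knows exactly.

The CIRFE estimator of Sahu, Jakovetić and Kar [9] suggests how to do this. There, each agent keeps only the coordinates in its *interest set*. Consensus on a coordinate runs only among the interested agents, so it conserves that coordinate's sum over them. Only the local *innovation* terms change the sum.

We use one coordinate for each highly loaded node, called a source. Only nodes with substantial load take part in consensus on these coordinates, and only a coordinate's own source innovates. The source thus knows the exact sum of its coordinate, although it does not know which nodes hold it. Once that sum is large, one announcement withdraws a proportional load from all the holders.

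The sufficient condition for convergence in [9] is that the interested agents induce connected subgraphs. Our adversary can violate this. We show that if it does so too often, a second and much slower consensus process, run on the loads themselves, makes comparable progress. No theorem of [9] is needed.

Other borrowed ideas are:

- choosing coded messages using receiver feedback, from [10];
- counting by moving mass, with alarms for wrong size estimates, as in [11];
- quadratic potentials for averaging, as in [8];
- guessing the size and then verifying it, from [1].

## 2. The algorithm for a given size estimate

Fix $J$. For a power of two $r\ge2$, put
$$s=r^J,\qquad H=192s^2,\qquad N=200JrH^2,\qquad m_0=2^{14}s^3,$$
$$g_j=sr^j\quad(0\le j<J).$$
Note that $H=192r\,g_{J-1}$ and $m_0\le N/s$.

The number $N$ is our estimate of $n$. Until Section 5, assume that $n\le N$ and that all nodes know the largest identifier $\lambda$. Its owner is the *leader*.

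Each node $v$ has an integer *load* $x_v\ge0$. All nodes know an integer *account* $A$, initially $0$. Every operation preserves $A+\sum_vx_v$.

### 2.1 Auctions

An *offer* consists of a type, an identifier and an amount. It specifies a withdrawal from each node's load. Each node can compute its own withdrawal from the offer, and the withdrawals sum to the stated amount.

An *auction* takes $2N$ rounds. For $N$ rounds, nodes forward the lexicographically largest offer they have seen. The leader then issues a *verdict*: the largest offer it has seen, or "none". The verdict is forwarded for $N$ rounds. If it is an offer, all nodes make their withdrawals and add its amount to $A$.

By connectivity, a flooded message reaches a new node in every round until all nodes have it. Hence all nodes learn the verdict, and it is "none" only if no offer was made.

### 2.2 Windows

A *window at scale $M$* consists of $N$ *local rounds* followed by an auction. The scale $M$ is a positive multiple of $128sN$.

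The loads $x_v$ stay fixed during the local rounds. A node is *heavy* if $x_v\ge M/2$, and *light* otherwise. It is a *source* if $x_v>3M/4$. Two nodes *meet* when they are adjacent in a local round of the current window.

Three processes start afresh in each window and run simultaneously.

**(a) Stars.** Each node $v$, heavy or light, records the set $P_v$ of heavy nodes it has met. It becomes a *hub* when $|P_v|\ge s$.

After the local rounds, each hub $v$ makes a *star offer* of amount $|P_v|M/2$. Under this offer, every heavy node that met $v$ withdraws $M/2$.

**(b) Slow consensus.** Each node keeps a tentative load $y_v$, initially $x_v$. Define
$$\theta_{uv}=\begin{cases}M/(64s)&\text{if $u$ and $v$ are both heavy},\\ M/32&\text{otherwise.}\end{cases}$$
In each local round, on every edge $uv$ with $\Delta=y_u-y_v\ge\theta_{uv}$, the amount $f=\lfloor\Delta/(2N)\rfloor$ moves from $y_u$ to $y_v$. All these transfers use the values at the start of the round.

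**(c) Fast consensus.** For each source $a$, each heavy node $v$ holds an integer amount $z_v^a$ of *dye* $a$. Initially $z_v^a=0$ for $v\ne a$. The source keeps $z_a^a=H$ at all times by replacing any dye that it gives away. It records the total $I_a$ that it has given away.

A node cannot broadcast its whole dye vector. Instead it keeps $J$ approximations $\hat z_{v,j}$, one for each $0\le j<J$. Initially they equal $z_v$. After each round, whenever $|z_v^a-\hat z_{v,j}^a|\ge g_j$, the node sets $\hat z_{v,j}^a=z_v^a$ and appends $(a,z_v^a)$ to its *$j$-th log*. Thus, at the start of every round,
$$|z_v^a-\hat z_{v,j}^a|<g_j. \tag{1}$$
The $j$-th log, together with the node's identifier and source flag, determines $\hat z_{v,j}$.

In every local round, each heavy node broadcasts one coded symbol of each log, as described in Section 2.3. We use the following terms for an edge between two heavy nodes in a given round.

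- It is *$j$-synced* if, after receiving this round's messages, each endpoint can decode the other's current $j$-th log.
- It is *usable* if its endpoints met in an earlier round and neither is a hub at the start of this round.
- The *level* of a usable edge is the least $j$ for which it is $j$-synced, if there is one.

On each usable edge $uv$ of level $j$, and for each $a$ with
$$\hat z_{u,j}^a-\hat z_{v,j}^a\ge6g_j,$$
one unit of dye $a$ moves from $u$ to $v$. We call this a *move*. Both endpoints compute the same moves, so the moves need no further communication.

After the local rounds, each source $a$ with $I_a\ge sH$ makes a *dye offer* of amount $I_aM/(2H)$. Under this offer, each heavy node $v\ne a$ withdraws $z_v^aM/(2H)$.

**End of the window.** The nodes hold an auction. If the verdict is an offer, it is applied to $x$ and $y$ is discarded. If the verdict is "none", every node sets $x_v=y_v$.

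### 2.3 Coding the logs

Let $p$ be the least prime larger than $\lambda^2N$. A log entry lies in $\{1,\dots,\lambda\}\times\{0,\dots,H\}$ (see Lemma 4), so it can be encoded in $\mathbb F_p$. A log has at most $\lambda N$ entries.

To send a symbol of a nonempty log $(w_1,\dots,w_\ell)$, node $u$ chooses $\alpha\in\mathbb F_p$ and broadcasts
$$\Big(\ell,\ \alpha,\ \sum_{i=1}^{\ell}w_i\alpha^{i-1}\Big).$$
For an empty log it sends only $\ell=0$.

Let $R_{uv}\subseteq\mathbb F_p^\ell$ be the span of the coefficient vectors that $v$ has received for this log, padded with zeros to the current length. Old equations stay valid because entries are only appended. We say that $v$ *can decode* when $R_{uv}=\mathbb F_p^\ell$. Links are symmetric, so $u$ knows which symbols $v$ has received. Hence both nodes know $R_{uv}$.

Node $u$ chooses the least $\alpha$ such that
$$(1,\alpha,\dots,\alpha^{\ell-1})\notin R_{uv}$$
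for every $v$ that it has met and that cannot yet decode. For a node that $u$ has never met, this condition holds automatically.

### 2.4 Epochs

An *epoch at scale $M$* consists of $4N/s+1$ windows at scale $M$, followed by $2m_0$ further auctions. In these final auctions, each node with $x_v>7M/8$ offers its own entire load.

An epoch takes $O(N^2/s)$ rounds.

## 3. Basic properties

Lemmas 3 and 4 do not use the assumption $n\le N$.

**Lemma 3.** The required $\alpha$ always exists. For heavy nodes $u$ and $v$, the number of their meetings that are not $j$-synced is at most the sum of the final lengths of their $j$-th logs.

*Proof.* If $R_{uv}\ne\mathbb F_p^\ell$, take a nonzero vector $c$ orthogonal to it. Any $\alpha$ whose coefficient vector lies in $R_{uv}$ is a root of $\sum_ic_iX^{i-1}$. So $v$ excludes fewer than $\lambda N$ values. There are at most $\lambda$ nodes and $p>\lambda^2N$, so some value remains.

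Every meeting after which $v$ still cannot decode has increased $\dim R_{uv}$. This dimension never decreases and is at most the final length of the log. Adding the two directions gives the bound. ∎

**Lemma 4.** At all times,
$$0\le z_v^a\le H\qquad\text{and}\qquad \sum_{v\ne a}z_v^a=I_a.$$
The number of moves of dye $a$ so far is at most $HI_a/s$.

*Proof.* A usable edge at $v$ leads to a member of $P_v$, and $v$ is not a hub. So each node has fewer than $s$ usable edges in a round.

By (1), a move from $u$ to $v$ requires $z_u^a-z_v^a>4g_j\ge4s$ at the start of the round. Perform the round's moves of dye $a$ one at a time. Each value changes by less than $s$ during the round, so $z_u^a-z_v^a>2s$ still holds just before the move. The values therefore stay in $[0,H]$, and dye never moves into its own source. Moves between other nodes preserve the sum, which proves the identity.

Let
$$\Phi_a=\sum_{v\ne a}z_v^a(2H-z_v^a)\le2HI_a.$$
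This is initially zero. A move from $u$ to $v$ increases it by $2(z_u^a-z_v^a)-2$ if $u\ne a$, and by $2(H-z_v^a)-1$ if $u=a$. Both are at least $2s$, which gives the bound on the number of moves. ∎

In particular, the withdrawals of a dye offer sum to its stated amount.

**Lemma 5.** Applying a star or dye offer keeps all loads nonnegative and decreases $\|x\|_2^2$ by at least $sM^2/4$.

*Proof.* Only heavy nodes withdraw. Each withdraws some $\delta_v\le M/2\le x_v$, and $\sum_v\delta_v\ge sM/2$. The decrease is
$$\sum_v\delta_v(2x_v-\delta_v)\ge\frac M2\sum_v\delta_v\ge \frac{sM^2}4. \qquad∎$$

Let $D=\sum f\Delta$, where the sum is over all slow transfers in a window.

**Lemma 6.** Each round of slow consensus multiplies $y$ by a doubly stochastic matrix. Over the window, $\|y\|_2^2$ decreases by at least $D$.

*Proof.* Give an edge the weight $\omega_{uv}=f/\Delta$ if it carries a transfer, and weight zero otherwise. Then
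$$y'_v=y_v+\sum_u\omega_{uv}(y_u-y_v),\qquad 0\le\omega_{uv}=\omega_{vu}\le\frac1{2N}. \tag{2}$$
So $y'=(I-L)y$, where $L$ is the weighted Laplacian. Since $n\le N$, the weighted degrees are at most $1/2$. Hence $I-L$ is doubly stochastic and $0\preceq L\preceq I$. It follows that
$$\|y'\|_2^2\le\|y\|_2^2-y^\top Ly.$$
Finally, $y^\top Ly$ is the sum of $f\Delta$ over this round's transfers. ∎

We also need a standard fact about trees.

**Lemma 7.** A tree with at least $k\ge1$ edges is a union of edge-disjoint subtrees, each with between $k$ and $3k-1$ edges.

*Proof.* Suppose the tree has at least $3k$ edges. Root it, and take a deepest vertex with at least $k$ edges below it. Each branch at this vertex, meaning a child's subtree together with its connecting edge, has at most $k$ edges. So some union of these branches has between $k$ and $2k-1$ edges. Remove that union and repeat on the remaining tree, which has more than $k$ edges. ∎

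## 4. A window with many sources makes progress

**Proposition 8.** If a window has $m\ge m_0$ sources and no offer is made, then $D\ge sM^2$.

*Proof.* Since no offer is made, the following two facts hold.

- **(F1)** Every node meets fewer than $s$ distinct heavy nodes during the window.
- **(F2)** Every source has $I_a<sH$ throughout. By Lemma 4, there are fewer than $mH^2$ moves in total.

In each local round, consider the subgraph of $G_t$ induced by the heavy nodes. Call a component of this subgraph *small* if it has at most $2s$ nodes, and *large* otherwise. There are $mN$ pairs $(a,t)$ consisting of a source and a local round. Call such a pair small or large according to the component containing $a$ in round $t$.

We first show that fewer than half of the pairs are large. We then show that the small pairs force $D$ to be large.

**Step 1: the total cost of outdated information.** For an edge $e$ between heavy nodes in round $t$, define
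$$c_t(e)=\begin{cases}0&\text{if $e$ is usable and has level }0,\\ 8g_j&\text{if $e$ is usable and has level }j\ge1,\\ H&\text{otherwise.}\end{cases}$$
If dye $a$ does not move across $e=uv$ in round $t$, then at the start of that round
$$|z_u^a-z_v^a|\le8s+c_t(e). \tag{3}$$
Indeed, on an edge of level $j$ the approximations differ by less than $6g_j$, so by (1) the true values differ by less than $8g_j$. On any other edge they differ by at most $H$.

Each entry for dye $a$ in the $j$-th log of $v$ requires at least $g_j$ new moves of that dye at $v$. A move involves two nodes. By (F2), the $j$-th logs therefore have total length at most $2mH^2/g_j$. By Lemma 3 and (F1), at most
$$\frac{2smH^2}{g_j}$$
meetings between heavy nodes are not $j$-synced.

A usable edge of level $j+1$ is not $j$-synced and costs $8rg_j$. A usable edge with no level is not $(J-1)$-synced and costs $192rg_{J-1}$. There are no hubs, so an edge between heavy nodes is unusable only at a first meeting. By (F1), there are at most $Ns/2$ such first meetings. Altogether,
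$$\sum_{t,e}c_t(e)\le\frac{NsH}{2}+\sum_{j=0}^{J-1}192rg_j\cdot\frac{2smH^2}{g_j}
=\frac{NsH}2+384JrsmH^2. \tag{4}$$

**Step 2: fewer than half of the pairs are large.** In each round, take a spanning tree of each large component and split it using Lemma 7 with $k=2s$. The resulting pieces are edge-disjoint and cover the nodes of the large components. Each has between $2s+1$ and $6s$ nodes.

Let $(a,t)$ be a large pair such that dye $a$ does not move in round $t$. Let $T$ be a piece containing $a$. Since $I_a<sH$, fewer than $2s$ nodes other than $a$ hold at least $H/2$ of dye $a$. So $T$ contains a node $v$ with $z_v^a<H/2$.

Sum (3) along the path from $a$ to $v$ in $T$. This gives
$$\frac H2<6s\cdot8s+\sum_{e\in T}c_t(e)=\frac H4+\sum_{e\in T}c_t(e).$$
Thus $T$ has cost greater than $H/4$. A piece contains at most $6s$ sources. By (4), the number of these pairs is at most
$$\frac{24s}{H}\sum_{t,e}c_t(e)\le12Ns^2+48JrmH^2.$$

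By (F2), there are fewer than $mH^2$ pairs $(a,t)$ in which dye $a$ does move. The number of large pairs is therefore less than
$$12Ns^2+49JrmH^2\le\frac{mN}4+\frac{mN}4,$$
using $m\ge48s^2$ and $N=200JrH^2$. Hence
$$\text{the number of small pairs exceeds }mN/2\ge8192s^3N. \tag{5}$$

**Step 3: small pairs force slow consensus to make progress.** Suppose, for a contradiction, that $D<sM^2$.

A small component $C$ is not the whole network, because $n\ge m>2s$. Since $G_t$ is connected, $C$ has a neighbor outside it, and that neighbor is light. Fix one such neighbor $b(C,t)$.

Call a node *displaced* if the slow transfers into and out of it total at least $M/16$ over the window. A node that is not displaced satisfies $|y_v-x_v|<M/16$ throughout. Every small pair $(a,t)$, with component $C$, falls into at least one of three cases.

*Case 1: $a$ is displaced.* Every transfer has $\Delta\ge M/(64s)$. So the transfers at a displaced source contribute at least $M^2/(1024s)$ to $D$. Each transfer has two endpoints, so there are fewer than $2048s^2$ displaced sources. This case covers fewer than $2048s^2N$ pairs.

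*Case 2: $b(C,t)$ is displaced.* Every transfer at a light node has $\Delta\ge M/32$. So the transfers at a displaced light node contribute at least $M^2/512$ to $D$, and there are fewer than $1024s$ such nodes. By (F1), each is adjacent to fewer than $s$ small components in a round. Each of those components has at most $2s$ sources. This case covers fewer than $2048s^3N$ pairs.

*Case 3: neither $a$ nor $b=b(C,t)$ is displaced.* At the start of round $t$ we then have $y_a-y_b>M/8$. Take a simple path from $a$ to $b$ with all nodes except $b$ in $C$. It has at most $2s$ edges.

On the edges of this path that carry no transfer, the absolute differences of $y$ sum to at most
$$2s\cdot\frac{M}{64s}+\frac M{32}=\frac M{16}.$$
So the differences $\Delta$ on the other edges sum to at least $M/16$. On each of those edges, $\Delta\ge M/(64s)\ge2N$, and hence $f\ge\Delta/(4N)$. By Cauchy–Schwarz, the path contributes at least
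$$\frac1{4N}\cdot\frac{(M/16)^2}{2s}=\frac{M^2}{2048sN}$$
to $D$.

Paths belonging to different components in the same round share no edge. So fewer than $2048s^2N$ pairs $(C,t)$ arise in this case. They cover fewer than $4096s^3N$ pairs $(a,t)$.

The three cases together cover fewer than $8192s^3N$ pairs, contradicting (5). ∎

**Proposition 9.** If an epoch at scale $M$ starts with all loads in $[0,M]$, it ends with all loads in $[0,7M/8]$. It preserves $A+\sum_vx_v$.

*Proof.* By Lemmas 4–6, windows preserve $A+\sum_vx_v$ and keep the loads in $[0,M]$.

A window with at least $m_0$ sources decreases $\|x\|_2^2$ by at least $sM^2/4$. This follows from Lemma 5 if an offer is made, and from Proposition 8 and Lemma 6 otherwise. Initially $\|x\|_2^2\le NM^2$. So at least one of the $4N/s+1$ windows starts with fewer than $m_0$ sources. At that moment,
$$\Psi:=\sum_v\max\{x_v-3M/4,\,0\}<m_0M/4.$$

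Withdrawals do not increase $\Psi$. By convexity, neither does multiplication by a doubly stochastic matrix. Hence, after the last window, fewer than $2m_0$ nodes have load above $7M/8$. The final auctions move all their loads into the account. ∎

## 5. Removing the assumption on $n$

We run *trials* with $r=2,4,8,\dots$. For a trial, let $E$ be the least integer with $(7/8)^E<1/(2N)$, and put
$$K=8^E\cdot128sN.$$
Then $E=O(\log N)$ and $K=N^{O(1)}$. A trial has a fixed length and four stages.

1. Nodes forward the largest identifier they have seen for $N$ rounds. Each node takes the result as its own value of $\lambda$, which we call its leader.
2. Nodes set $x_v=K$ and $A=0$. They run epochs at the scales $K(7/8)^i$ for $i=0,\dots,E-1$.
3. A node *fails* if $A>NK$ or $x_v\ge K/(2N)$.
4. For $2N$ rounds, nodes broadcast only their leader and whether they have failed.

From stage 2 on, every message carries the sender's leader and status. A node is *live* until it fails. A failed node only announces its failure for the rest of the trial.

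A live node performs the operations of Section 2 only with live neighbors that have the same leader. Verdicts for leader $\lambda$ are issued only by node $\lambda$, and only if it is live and is its own leader. A node also fails, after completing the current round's updates, in any of these situations:

- it has a failed neighbor, or a neighbor with a different leader;
- it has more than $2N$ neighbors;
- an auction ends and it has not received the verdict.

A node that is live after stage 4 outputs $\lceil A/K\rceil$ and halts. A failed node starts the next trial.

Let $A_\lambda$ be the total amount in the verdicts issued so far by $\lambda$. Between auctions, every live node with leader $\lambda$ has $A=A_\lambda$. The next lemma holds whether or not $n\le N$.

**Lemma 10.** Throughout stage 2, every set $S$ of at most $2N$ live nodes with leader $\lambda$ satisfies
$$\sum_{v\in S}(K-x_v)\le A_\lambda.$$
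During a window, the same inequality holds with $y$ in place of $x$.

*Proof.* We use induction over time. The claim holds initially. It is preserved when nodes fail, and when $x$ is copied to $y$ or $y$ to $x$.

Suppose an offer is applied. The withdrawals it specifies are nonnegative and sum to its amount. For dye offers this is Lemma 4, with the dye of failed nodes regarded as frozen. The nodes of $S$ make only some of these withdrawals, while $A_\lambda$ grows by the whole amount. So the inequality is preserved.

Now consider a round of slow consensus. Let $S$ be a set as in the statement whose members are live after the round. Each member had at most $2N$ neighbors, all of them live with leader $\lambda$ at the start of the round. Put $d_v=K-y_v$. The update rule (2) gives
$$\sum_{v\in S}d'_v=\sum_u\mu_ud_u,\qquad
\mu_u=\begin{cases}1-\sum_{v\notin S}\omega_{uv}&u\in S,\\ \sum_{v\in S}\omega_{uv}&u\notin S.\end{cases}$$
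The degree bound gives $\mu_u\in[0,1]$ for $u\in S$. The bound $|S|\le2N$ gives the same for $u\notin S$. Also $\sum_u\mu_u=|S|$.

A vector with entries in $[0,1]$ and integer sum $|S|$ is a convex combination of indicator vectors of $|S|$-element subsets of its support. The induction hypothesis applies to each of these subsets, so $\sum_u\mu_ud_u\le A_\lambda$. ∎

**Lemma 11.** In every trial, either all nodes fail or all nodes output $n$. If $n\le N$, all nodes output $n$.

*Proof.* Suppose $2N$ nodes with the same leader $\lambda$ are live after stage 3. Each has load below $K/(2N)$, so Lemma 10 gives
$$A_\lambda>(2N-1)K\ge NK.$$
These nodes would then have failed in stage 3. So each leader has fewer than $2N$ live nodes at the start of stage 4.

If the live nodes with a given leader form a nonempty proper subset of the network, connectivity makes at least one of them fail in the next round. Therefore all nodes fail by the end of stage 4, unless at its start all nodes are live and share one leader.

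In that remaining case $n<2N$, and no node fails in stage 4. Every verdict reached every node, and every slow transfer was made by both endpoints. Hence
$$A+\sum_vx_v=nK.$$
Since $0\le\sum_vx_v<K$, the output $\lceil A/K\rceil$ equals $n$.

Finally, suppose $n\le N$. All floods complete and all degrees are below $N$, so nobody fails in stage 2. By Proposition 9, stage 2 ends with $x_v\le K(7/8)^E<K/(2N)$ and $A\le nK\le NK$. So nobody fails in stage 3 or stage 4. ∎

**Proof of Theorem 1.** Lemma 11 gives correctness and simultaneous termination.

The estimate $N$ grows by the constant factor $2^{4J+1}$ between trials, so every executed trial has $N=O(n)$. A trial takes $O((N^2/s)\log N)$ rounds, and $s=\Theta(N^{J/(4J+1)})$. The trial lengths grow geometrically, and
$$2-\frac J{4J+1}=\frac74+\frac1{16J+4}.$$
This gives the stated running time.

A message contains a constant number of identifiers and flags. In addition, it contains at most a tentative load and $J$ coded symbols, or one offer or verdict. The loads and tentative loads of live nodes stay in $[0,K]$ even when $N<n$, because withdrawals never exceed the load and (2) is a convex combination at nodes of degree at most $2N$. Offer amounts are at most $nK$, and $p\le2\lambda^2N$. So every message has $O(\log n)$ bits.

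The local work consists of integer arithmetic, searches through a field of polynomial size, and linear algebra on matrices of polynomial size. ∎

**Proof of Corollary 2.** Choose $J$ with $1/(16J+4)<\varepsilon$. Compute $n$ by Theorem 1, and find the smallest and largest inputs by flooding. After a common shift, the inputs $b_v$ lie in $[0,B]$ for a known integer $B\ge1$ with $B=n^{O(1)}$.

Take the first estimate $N\ge n$. Let $E$ be least with $(7/8)^E<1/(2NB)$, and put $K=8^E\cdot128sN$. Start from $x_v=Kb_v$ and $A=0$, and run epochs at the scales $KB(7/8)^i$ for $0\le i<E$. By Proposition 9, the remaining load is less than $K$ in total. Hence
$$\sum_vb_v=\lceil A/K\rceil.$$
This gives the sum and the average.

The median follows by binary search on a threshold, using $O(\log n)$ sums of indicator inputs. The logarithmic factors are absorbed by the choice of $J$. ∎
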